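\documentclass[a4paper, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb, mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\defi}[1]{\textit{#1}}

\title{The largest spherical sets without an orthonormal basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How much of the unit sphere of~$\R^n$ can be covered by a measurable set that contains no orthonormal basis? It was known that the answer is bounded away from~$1$. We determine it exactly for all sufficiently large~$n$: up to rotations and null sets, the only largest set is the band~$|x_1| < 1/\sqrt n$, whose measure tends to~$0.6826\ldots$. We also show that the band is not optimal for~$n = 3$.
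\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Call a subset of the unit sphere~$S^{n-1} \subseteq \R^n$ \defi{frame-free} if no~$n$ of its points are pairwise orthogonal. With~$\omega$ denoting the uniform probability measure on the sphere, the subject of this paper is the parameter
\[
\beta_n = \sup\{\, \omega(A) : \text{$A \subseteq S^{n-1}$ is measurable and frame-free}\,\}.
\]

Let~$e$ be a unit vector. The numbers~$(e \cdot x)^2$ add up to~$1$ over any orthonormal basis, so the \defi{critical band}
\[
\{\, x \in S^{n-1} : |e \cdot x| < 1/\sqrt n\,\}
\]
is frame-free. Its measure~$b_n$ tends to~$b = \Prob(|N| < 1) = 0.6826\ldots$, where~$N$ is a standard Gaussian. More generally,~$\{Q < 0\}$ is frame-free for every quadratic form~$Q$ of trace zero.

Averaging over all bases gives~$\beta_n \leq 1 - 1/n$. This is sharp for~$n = 2$, and it is also the value that the recursive theta number of Castro-Silva, Oliveira, Slot, and Vallentin~\cite{CSOSV} gives for this problem. Zakharov~\cite{Zakharov} proved that there is an absolute constant~$c_0 < 1$ such that, for all~$n \geq 2$, every measurable set of measure at least~$c_0$ contains an orthonormal basis. This leaves open the value of~$\beta_n$, even asymptotically. Recently, Czifra, Dúcz, Madarasi, Varga, and Zsámboki~\cite{CDMVZ} showed that~$\beta_3 \leq 7/11$.

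We solve the problem in all high dimensions; see also Table~\ref{tab:bounds}.

\begin{theorem}\label{thm:main}
There is~$n_0$ such that~$\beta_n = b_n$ for all~$n \geq n_0$. For these~$n$, every frame-free set of measure~$b_n$ differs from a critical band by a null set.
\end{theorem}

Some restriction on the dimension is necessary.

\begin{theorem}\label{thm:three}
We have~$\beta_3 > b_3 = 1/\sqrt3$.
\end{theorem}

The proof of Theorem~\ref{thm:main} uses compactness and gives no explicit~$n_0$. We do not determine~$\beta_n$ for~$3 \leq n < n_0$.

\begin{table}[t]
\begin{center}
\begin{tabular}{ccccc}
& & \multicolumn{2}{c}{\textsl{Earlier upper bounds}} & \\
$n$ & \textsl{Band} & \textsl{Averaging} & \textsl{Best} & \textsl{This paper}\\
$3$ & $0.5773\ldots$ & $2/3$ & $7/11$ & $\beta_3 > b_3$\\
large & $b_n \to 0.6826\ldots$ & $1 - 1/n$ & some $c_0 < 1$ & $\beta_n = b_n$
\end{tabular}
\end{center}
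\medskip
\caption{What is known about~$\beta_n$. The bound~$7/11$ is from~\cite{CDMVZ} and the constant~$c_0$ from~\cite{Zakharov}.}
\label{tab:bounds}
\end{table}

\subsection{Slices and weak limits}

If we forbid two orthogonal points instead of~$n$, we get Witsenhausen's problem~\cite{Witsenhausen}. Bekker, Kuryatnikova, Oliveira, and Vera~\cite{BKOV} constructed converging hierarchies for it, and two of their ideas have counterparts in our proof. The first is to control a constraint on many points through its \defi{slices}: once the other points are fixed, what remains is a two-point kernel, to which harmonic analysis applies. The second drives their convergence proof. Orthogonal pairs form a null set, but the constraint on them survives a weak* limit, because the Jacobi polynomials decay with the degree. Weak* continuity of configuration counts is also central to the work of Castro-Silva~\cite{CastroSilva}.

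For bases, the number of points grows with the dimension, and after many slices we reach spheres on which the decay is too slow to be useful. We get around this in three steps.

In~\S\ref{sec:structure} we show that, in high dimension, a frame-free set whose measure is bounded away from~$1/2$ from above lies almost entirely in a set~$\{Q < 0\}$. Choosing vectors one at a time while tracking the measure of the slice is Zakharov's approach~\cite{Zakharov}; see also the sampling theorem of Klartag and Regev~\cite{KlartagR}. We add to it a geometric version of the absorbing method of Rödl, Ruciński, and Szemerédi~\cite{RRS}. The sets~$\{Q<0\}$ play the role of the space barriers to perfect matchings in hypergraphs~\cite{KeevashM}. This step already gives~$\beta_n \to b$.

In~\S\ref{sec:exact} we compare the amount by which a frame-free set beats the critical band with its distance from the family of all bands. A well-chosen slice increases the ratio of these quantities by at least a constant times~$1/n$. In~\S\ref{sec:fixed} we use weak* limits to show that the ratio is bounded in a fixed large dimension. Theorem~\ref{thm:main} follows because the harmonic series diverges.

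\section{Preliminaries}

If~$A$ is frame-free, then so is~$A \cup -A$. We therefore take all subsets of~$S^{n-1}$ to be Borel and symmetric, and all functions on it to be even. For a subspace~$V$, we write~$\omega_V$ for the uniform probability measure on its unit sphere. We use throughout that if~$A$ is frame-free and~$x \in A$, then~$A \cap x^\perp$ is frame-free in~$x^\perp$.

The letters~$c$ and~$C$ denote positive constants that may change from line to line. They are absolute unless we say otherwise, and~$X \asymp Y$ means~$cY \leq X \leq CY$.

\subsection{Harmonic analysis}

We write~$\|\cdot\|$ for the~$L^2$ norm and~$f_d$ for the component of a function or measure~$f$ in the spherical harmonics of degree~$d$. A \defi{form} is a quadratic form of trace zero, that is, a harmonic of degree~$2$.

Let~$P_d^n$ be the Gegenbauer polynomial for~$S^{n-1}$, with~$P_d^n(1) = 1$. For a uniformly random pair with~$x \cdot y = s$ we have $\E f(x) f(y) = \sum_d P_d^n(s) \|f_d\|^2$. The integral representation~\cite[Theorem~6.7.4]{AAR} reads $P_d^n(s) = \E(s + i\sqrt{1-s^2}\,z)^d$, where~$z$ is a coordinate of a random point of~$S^{n-2}$. Hence
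\begin{equation}\label{eq:limit}
\sup\nolimits_d |P_d^n(s) - s^d| \to 0 \quad\text{as~$n \to \infty$, uniformly for~$|s| \leq 3/4$.}
\end{equation}

Let~$Tf(x)$ be the mean of~$f$ on the unit sphere of~$x^\perp$. The operator~$T$ is self-adjoint and multiplies~$f_d$ by~$\lambda_d = P_d^n(0)$. These numbers vanish for odd~$d$, and $\lambda_{2l} = (-1)^l \prod_{i=1}^l (2i-1)/(n+2i-3)$. For fixed~$n$ they are~$O(d^{-(n-2)/2})$, and~$|\lambda_d/\lambda_4|$ is nonincreasing in~$n$ for~$d \geq 4$. So for~$n \geq 12$,
\begin{equation}\label{eq:eigen}
\lambda_2 = -1/(n-1) \qquad\text{and}\qquad \sum_{d \geq 3} d^3 |\lambda_d| \leq C/n^2.
\end{equation}
In particular~$\|Tf - f_0\| \leq \|f\|/(n-1)$. By conditioning on~$x_1$ and using induction, we see that a random orthonormal tuple~$(x_1, \ldots, x_r)$ satisfies
\begin{equation}\label{eq:indep}
\E \prod_{i=1}^r f^i(x_i) = \prod_{i=1}^r \int f^i\, d\omega + O_r(1/n)
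\end{equation}
for any functions~$0 \leq f^i \leq 1$.

Harmonics~$P$ of degree~$d$ satisfy~$\|P\|_4 \leq 3^{d/2}\|P\|$ by hypercontractivity~\cite{Beckner}. Dually,
\begin{equation}\label{eq:hyper}
\|f_d\| \leq 3^{d/2} \|f\|_{4/3}.
\end{equation}
The Carbery--Wright inequality~\cite{CarberyW} for Gaussian space gives
\begin{equation}\label{eq:anti}
\omega(|Q| < \delta) \leq C\sqrt\delta \quad\text{for every form~$Q$ with~$\|Q\| = 1$.}
\end{equation}

Finally, write $P_d^n = \sum_j c_{d,j} P_j^{n-1}$. By the addition formula, the mean over~$x$ of~$\|(f|_{x^\perp})_j\|^2$ is~$\sum_d c_{d,j}\|f_d\|^2$; thus~$c_{d,0} = \lambda_d^2$. For even~$d \geq 2$, Gegenbauer's connection formula~\cite[\S7.1]{AAR} gives
\[
\frac{c_{d,2}}{c_{d,0}} = \frac{n+d-2}{n+d-1} \cdot \frac{d}{d-1} \cdot \frac{(n+1)(n-2)}{2} \leq n^2.
\]
Consequently,
\begin{equation}\label{eq:restrict}
\int \|(f|_{x^\perp})_2\|^2\, d\omega(x) \leq C\|f\|^2/n^2 \quad\text{if~$f$ is even and~$f_2 = 0$.}
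\end{equation}

\subsection{Bands}

Given an axis~$e \in S^{n-1}$, put~$g(x) = \sqrt n\, e \cdot x$ and write
\[
x = (g/\sqrt n)\, e + \sqrt{1 - g^2/n}\; v
\]
with~$v$ in the unit sphere~$S^{n-2}$ of~$e^\perp$. By symmetry we work on the hemisphere~$g \geq 0$, with the measure doubled; functions of~$v$ need not be even. The coordinates~$g$ and~$v$ are independent,~$v$ is uniform, and~$g$ has density proportional to~$(1 - g^2/n)^{(n-3)/2}$. A \defi{band} is a set~$\{|g| < a\}$. We denote its measure by~$G_n(a)$, so~$b_n = G_n(1)$.

The \defi{excess} and the \defi{deviation} of a set~$A \subseteq S^{n-1}$ are
\[
\eps(A) = \omega(A) - b_n \qquad\text{and}\qquad \Psi(A) = \min_{e,\, a \geq 0} \int_{A \sd \{|g| < a\}} |g^2 - a^2|\, d\omega \leq 1.
\]
The integral equals $\int (\chi_A - \chi_{\{|g|<a\}})(g^2 - a^2)\, d\omega$. So for a minimizer,~$e$ is an eigenvector of~$\int_A x x^{\mathsf T} d\omega$ and~$G_n(a) = \omega(A)$. A band with~$a > 1$ contains an open set of orthonormal bases, hence a frame-free set with positive excess has positive deviation.

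\section{Large frame-free sets and quadrics}\label{sec:structure}

\begin{theorem}\label{thm:structure}
Let~$p > 1/2$ and~$\delta > 0$, and let~$n$ be large enough. If~$A \subseteq S^{n-1}$ is frame-free and~$\omega(A) \geq p$, then $\omega(A \cap \{Q \geq 0\}) < \delta$ for some nonzero form~$Q$.
\end{theorem}

If there is no such form, we will find in~$A$ all but a bounded number of the vectors of a basis, and then absorb what is left.

\subsection{Finding most of a basis}

A \defi{$K$-weight} on~$A$ is a function~$w$ with~$0 \leq w \leq K\chi_A$, $w_0 = 1$, and~$w_2 = 0$.

\begin{lemma}\label{lem:weight}
Let~$K \geq 1$.
\begin{enumerate}
\item[(i)] If~$A$ has no $K$-weight, then $\omega(A \cap \{Q \geq 0\}) < 1/K$ for some nonzero form~$Q$.
\item[(ii)] There are~$K'$ and~$\delta_K \in (0, 1/2)$, depending only on~$K$, such that if~$0 \leq w \leq K\chi_A$, $w_0 \geq 1/2$, and~$\|w_2\| \leq \delta_K$, then~$A$ has a $K'$-weight.
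\end{enumerate}
\end{lemma}

\begin{proof}
For~(i) we may assume~$\omega(A) \geq 1/K$. The components~$w_2$ of the probability densities~$w \leq K\chi_A$ form a compact convex set that misses~$0$. So some form~$Q$ has~$\langle w, Q\rangle < 0$ for all these~$w$. If~$A \cap \{Q \geq 0\}$ had measure at least~$1/K$, its normalized characteristic function would violate this.

For~(ii), use~\eqref{eq:anti} to choose~$\gamma \in (0,1)$ with~$\omega(|Q| < \gamma) \leq 1/(8K)$ for all forms of norm~$1$. If~$A$ has no $K'$-weight, then the normalized form from~(i) satisfies
\[
\langle w, Q\rangle = 2\langle w, Q_+\rangle - \langle w, |Q|\rangle \leq 2K/\sqrt{K'} - 3\gamma/8.
\]
For large~$K'$ this is less than~$-\gamma/4$, so~$\delta_K = \gamma/4$ works.
\end{proof}

Given~$0 \leq w \leq K\chi_A$, $0 \leq f \leq 1$, and~$s \in [0,1]$, define the \defi{potential} of a subspace~$V$ as
\[
\Phi(V) = ((w|_V)_0 - 1)^2 + \|(w|_V)_2\|^2 + ((f|_V)_0 - s)^2.
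\]

\begin{lemma}\label{lem:descent}
There is~$C_K$ such that, if~$n \geq m \geq 12$ and~$\Phi(\R^n) + C_K/m \leq \delta_K^2$, then some $m$-dimensional subspace~$V$ has the following properties:~$V^\perp$ has an orthonormal basis in~$A$, the set~$A \cap V$ has a $K'$-weight, and~$\Phi(V) \leq \Phi(\R^n) + C_K/m$.
\end{lemma}

\begin{proof}
Let~$u$ be any $K'$-weight on~$S^{k-1}$. We claim that
\begin{equation}\label{eq:potential}
\int u(x) \Phi(x^\perp)\, d\omega(x) \leq \Phi(\R^k) + C_K/k^2.
\end{equation}
Since~$u_2 = 0$, for every function~$F$ we get from~\eqref{eq:eigen} that
\[
|\langle u, TF\rangle - F_0| \leq C_K\|F\|/k^2 \quad\text{and}\quad \langle u, (TF - F_0)^2\rangle \leq C_K\|F\|^2/k^2.
\]
This takes care of the first and last terms of~$\Phi$. For the middle term put~$r = w - w_0 - w_2$. Then
\[
\|(w|_{x^\perp})_2\|^2 = T(w_2^2 + 2w_2 r)(x) - Tw_2(x)^2 - 2\,Tw_2(x)\, Tr(x) + \|(r|_{x^\perp})_2\|^2.
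\]
The function~$w_2^2 + 2w_2r$ has mean~$\|w_2\|^2$ and, by hypercontractivity, norm at most~$C_K$. The last three terms contribute~$O_K(k^{-2})$ by~\eqref{eq:eigen} and~\eqref{eq:restrict}. This proves~\eqref{eq:potential}.

Now start with~$V = \R^n$. As long as~$\Phi(V) \leq \delta_K^2$, Lemma~\ref{lem:weight} gives a $K'$-weight on~$A \cap V$. By~\eqref{eq:potential} we can then pass to~$V \cap x^\perp$ for some~$x \in A \cap V$, increasing the potential by at most~$C_K/(\dim V)^2$. Down to dimension~$m$ these increments add up to at most~$C_K/m$.
\end{proof}

\subsection{Absorbing the remainder}

Call a plane \defi{good} if a set of positive measure of its orthonormal bases lies in~$A$. A point~$y \notin A$ is \defi{$\gamma$-absorbable} if the points~$x \in A \cap y^\perp$ that span a good plane with~$y$ have measure at least~$\gamma$ in~$y^\perp$.

\begin{lemma}\label{lem:absorb}
For~$1/2 < p_0 < p_1 < 1$ there is~$\gamma > 0$ such that, if~$n$ is large and~$p_0 \leq \omega(A) \leq p_1$, then the set~$A'$ of $\gamma$-absorbable points has measure at least~$\gamma$.
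\end{lemma}

The idea is that a function with half a derivative in~$L^2$ cannot jump (cf.\ Brezis~\cite{Brezis}). To make it independent of the dimension we use the subadditivity argument of Kindler, Kirshner, and O'Donnell~\cite{KKO}.

\begin{proof}
Let~$h(y)$ be the probability that a random plane through~$y$ is good. Put~$\sigma = (p_0 - 1/2)/2$ and let~$\gamma \leq \sigma/2$. By Fubini's theorem,~$h \geq T\chi_A$ almost everywhere on~$A$. Outside~$A \cup A'$ we have~$h \leq 1 - T\chi_A + \gamma$. Since~$\|T\chi_A - \omega(A)\| \to 0$, there is a set~$Z$ of measure at most~$\omega(A') + o(1)$ outside which~$h \geq 1/2 + \sigma$ on~$A$ and~$h \leq 1/2 - \sigma$ off~$A$. It suffices to bound~$\omega(Z)$ from below in terms of~$p_0$ and~$p_1$.

Extend functions to~$\R^n$ as constant along rays. Let~$X$ and~$Y$ be independent standard Gaussian vectors, put~$Y_\theta = Y\cos\theta + X\sin\theta$, and denote by~$u^{(d)}$ the Hermite component of degree~$d$ of a function~$u$. Then $\E\, u(Y) u(Y_\theta) = \sum_d \cos^d\theta\, \|u^{(d)}\|^2$. Let~$H$ be the indicator that~$X$ and~$Y$ span a good plane. It is unchanged by rotating the pair~$(X, Y)$, so
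\[
\langle h, u\rangle = \E\Bigl[H \cdot \frac1{2\pi}\int_0^{2\pi} u(Y_\theta)\, d\theta\Bigr] \leq \Bigl(\sum_d \frac{C\|u^{(d)}\|^2}{\sqrt{d+1}}\Bigr)^{1/2}.
\]
By duality $\sum_d \sqrt d\, \|h^{(d)}\|^2 \leq C$. As~$1 - \cos^d\theta \leq \min\{1, d\theta^2\}$ on~$[0, \pi/4]$, we get
\begin{equation}\label{eq:half}
\int_0^{\pi/4} \E(h(Y) - h(Y_\theta))^2\, \frac{d\theta}{\theta^2} \leq C.
\end{equation}

The function $r(\theta) = \Prob(\chi_A(Y) \neq \chi_A(Y_\theta))$ is subadditive. Since~$\chi_A$ is even, the Hermite expansion gives~$r(\theta) \geq \omega(A)(1 - \omega(A))$ on~$[\pi/4, \pi/2]$. Hence~$r(\theta) \geq c_1\theta$ on~$[0, \pi/4]$, where~$c_1 = (1 - p_1)/\pi$. The expectation in~\eqref{eq:half} is thus at least~$4\sigma^2(c_1\theta - 2\omega(Z))_+$. Because~$\int_0 d\theta/\theta$ diverges,~\eqref{eq:half} gives the required bound on~$\omega(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
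Say that~$p$ is \defi{sufficient} if, for every~$K$ and all~$n$ large in terms of~$p$ and~$K$, every set of measure at least~$p$ that has a $K$-weight contains an orthonormal basis. By Lemma~\ref{lem:weight}(i), we must show that every~$p > 1/2$ is sufficient. By Zakharov's theorem, every~$p \geq c_0$ is. Fix~$p_0 \in (1/2, c_0)$ and take~$\gamma$ from Lemma~\ref{lem:absorb} with~$p_1 = c_0$. It is enough to prove that~$p \geq p_0$ is sufficient whenever~$p + \gamma/4$ is.

So let~$p \leq \omega(A) \leq c_0$ and let~$w$ be a $K$-weight on~$A$. Choose~$m \geq 12$ with $2C_K/m \leq \min\{\delta_K, \gamma/4\}^2$ and so large that the sufficiency of~$p + \gamma/4$ applies to~$K'$ in dimension~$m$. Choose~$r$ so that~$r$ independent trials with success probability~$\gamma$ give at least~$m$ successes with probability at least~$3/4$. Then let~$n \to \infty$.

Take a random orthonormal tuple~$(x_1, \ldots, x_r)$ conditioned to lie in~$A$; by~\eqref{eq:indep} the condition has probability at least~$2^{-r}$. Let~$W$ be its orthogonal complement. Let~$A''$ consist of~$A \cap W$ and of those~$y \in A' \cap W$ that span a good plane with at least~$m$ of the~$x_i$. Choosing~$y$ first and applying~\eqref{eq:indep} in~$y^\perp$, we get
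\[
\E\, \omega_W(A'') \geq \omega(A) + \tfrac34\omega(A') - o(1) \geq p + 3\gamma/4 - o(1).
\]
Applying~\eqref{eq:potential}~$r$ times with~$u = 1$ shows that the first two terms of~$\Phi(W)$ have expectation~$o(1)$, before and hence after conditioning. So we can fix a tuple for which these terms are~$o(1)$ and~$\omega_W(A'') \geq p + \gamma/2$.

Apply Lemma~\ref{lem:descent} in~$W$ with~$f = \chi_{A''}$ and~$s = \omega_W(A'')$. We get an $m$-dimensional subspace~$V$ whose complement in~$W$ has an orthonormal basis in~$A$, and such that~$A'' \cap V$ has a $K'$-weight and measure at least~$p + \gamma/4$. So~$V$ has an orthonormal basis in~$A''$. Match each of its vectors~$y \notin A$ to its own~$x_i$ with which it spans a good plane, and replace the pair~$\{x_i, y\}$ by an orthonormal basis of that plane lying in~$A$. The result is an orthonormal basis of~$\R^n$ in~$A$.
\end{proof}

\subsection{The asymptotic answer}

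The next theorem is proved in Appendix~\ref{apx:quadrics}. For positive-semidefinite Gaussian quadratic forms, extremal problems of this kind were solved by Székely and Bakirov~\cite{SzekelyB}.

\begin{theorem}\label{thm:quadrics}
Every nonzero form~$Q$ satisfies~$\omega(Q < 0) \leq b$. If~$n \to \infty$ and~$\omega(Q < 0) \to b$ along a sequence of forms, then~$\{Q < 0\}$ differs from a critical band by a set of measure~$o(1)$.
\end{theorem}

Since~$b_n \to b > 1/2$, Theorems~\ref{thm:structure} and~\ref{thm:quadrics} show that~$\beta_n \to b$, and that a frame-free set of measure at least~$b_n$ is within~$o(1)$ of a critical band. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:stability}
\eps(A) + \Psi(A) = o(1) \quad\text{uniformly over frame-free~$A$ with~$\eps(A) \geq 0$.}
\end{equation}

\section{The exact answer}\label{sec:exact}

Theorem~\ref{thm:main} comes from playing the following two results against each other. The first is proved in~\S\ref{sec:fixed}.

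\begin{theorem}\label{thm:fixed}
For every sufficiently large~$m$ there is~$L_m$ such that~$\eps(A) \leq L_m \Psi(A)$ for all frame-free~$A \subseteq S^{m-1}$.
\end{theorem}

\begin{lemma}\label{lem:step}
There is~$c_* > 0$ such that the following holds for all large~$n$. If~$A \subseteq S^{n-1}$ is frame-free,~$\Psi(A) > 0$, and~$\eps(A) \geq L\Psi(A)$ for some~$L \geq 0$, then some~$x \in A$ satisfies
\[
\eps(A \cap x^\perp) > (L + c_*/n)\, \Psi(A \cap x^\perp).
\]
\end{lemma}

\begin{proof}
Write~$\eps$, $\Psi$, $\eps_x$, and~$\Psi_x$ for the excess and deviation of~$A$ and of~$A \cap x^\perp$. The notation~$o(\cdot)$ refers to~$n \to \infty$, uniformly in~$A$; by~\eqref{eq:stability},~$\eps$ and~$\Psi$ are~$o(1)$. We construct a measure~$w$ on~$A$ of mass~$M = 1 + o(1)$ such that
\begin{equation}\label{eq:goal}
\int (\eps_x - \eps)\, dw \geq \frac cn (\eps + \Psi) \qquad\text{and}\qquad \int \Psi_x\, dw \leq M\Psi + o(\Psi/n).
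\end{equation}
For a small enough~$c_*$, independent of~$L$, the function~$\eps_x - (L + c_*/n)\Psi_x$ then has positive integral, which proves the lemma.

Let~$B = \{|g| < a\}$ be a band attaining~$\Psi$, so~$a - 1 \asymp \eps$. Put
\[
t = g^2 - a^2, \qquad h = \chi_A - \chi_B, \qquad F = A \cap \{t > 1\}.
\]
Then~$h_0 = 0$ and~$\int |th|\, d\omega = \Psi$. Let~$\nu$ be the law of~$t$ and~$\kappa$ its density at~$0$. On~$[-3/4, 1]$ this density lies in~$[c, C]$ and its derivative in~$[-C, -c]$.

\smallskip
\textit{Step 1: the measure.} For~$v \in S^{n-2}$ let~$S_v$ be the set of~$t \leq 1$ such that the point with coordinates~$(v, t)$ is in~$A$. Put
\[
\delta_v = \nu(S_v) - \nu(t < 0) \qquad\text{and}\qquad \psi_v = \int_{S_v \sd (-\infty, 0)} |t|\, d\nu,
\]
so that~$\E_v \delta_v = -\omega(F)$ and~$\E_v \psi_v + \int_F t\, d\omega = \Psi$. Let~$\Sigma_v$ be the support of~$\nu$ restricted to~$S_v$. We claim that there is a measure~$\pi_v$ on~$\Sigma_v \cap [-3/4, 1]$ with
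\begin{equation}\label{eq:pi}
\kappa \int t\, d\pi_v - \delta_v \asymp \psi_v \qquad\text{and}\qquad \int t^2\, d\pi_v \leq C\psi_v,
\end{equation}
which is a probability measure, except that it may be zero when~$\psi_v \geq c$.

Define~$\tau$ by~$\nu(t < \tau) = \nu(S_v)$. If~$\tau < -1/2$, then~$-\delta_v \asymp \psi_v \asymp 1$ and~$\pi_v = 0$ works. Otherwise let $\psi' = \int_{S_v \sd (-\infty, \tau)} |t - \tau|\, d\nu$. Then
\[
\psi_v = \psi' + \int_0^\tau t\, d\nu \asymp \psi' + \tau^2 \qquad\text{and}\qquad \kappa\tau - \delta_v \asymp \tau^2.
\]
The part of~$S_v$ above~$\tau$ has mass at least~$c\psi'$, so~$\Sigma_v$ reaches~$\tau' = \tau + c\psi'$ for a suitable~$c$. Let~$y$ be its smallest point in~$[\tau', 1]$. If~$\Sigma_v$ misses~$[-3/4, \tau']$, then~$\psi_v \asymp 1$ and the unit mass at~$y$ works. Otherwise let~$y'$ be its largest point in~$[-3/4, \tau']$, and let~$\pi_v$ be the probability measure on~$\{y', y\}$ with mean~$\tau'$. Its variance is
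\[
(y - \tau')(\tau' - y') \leq C\psi' + (y - \tau)(\tau - y')_+ \leq C\psi'.
\]
Indeed, if~$y' < \tau$, then the mass that~$S_v$ lacks in~$(y', \tau)$ must be made up at height at least~$y$. This proves the claim.

Replace each atom of~$\pi_v$ by the same mass distributed according to~$\nu$ on the points of~$S_v$ within distance~$\Psi^2$ of it. The moments in~\eqref{eq:pi} change by~$O(\Psi^2)$, which is negligible below. Let~$w^1$ be the measure on~$A$ obtained by averaging these measures over~$v$; it is absolutely continuous. Put
\[
w = w^1 + \Lambda \chi_F\, \omega,
\]
where~$\Lambda$ is a large absolute constant chosen in Step~3. The vanishing~$\pi_v$ have probability~$O(\Psi)$, and
\begin{equation}\label{eq:moments}
M = 1 + O(\Psi), \qquad \int t\, dw = O(\Psi), \qquad \int |t|\, dw = O(\sqrt\Psi).
\end{equation}
Here and below, the constants in~$O(\cdot)$ may depend on~$\Lambda$, but~$c$ and~$C$ do not.

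Let~$\bar w$ be the uniform probability measure on~$\{t = 0\}$ and put~$\zeta = w - \bar w$. We have
\begin{equation}\label{eq:components}
\|\zeta_d\| = O(d^2\sqrt\Psi) \qquad\text{and}\qquad \|h_d\| = O(d\sqrt\Psi) \qquad\text{for~$d \geq 1$.}
\end{equation}
To see this, let~$P$ be a harmonic of degree~$d$ and norm~$1$. Then $\|\nabla P\|^2 = d(d+n-2) \leq nd^2$, and~$\|\nabla^2 P\| \leq nd^2$ by Bochner's formula. Meridians are geodesics, and on the slab~$1/3 \leq g \leq 2$ the coordinate~$g$ is essentially~$\sqrt n$ times arc length. The one-dimensional Sobolev inequality on each meridian thus gives
\[
\E_v \sup |P|^2 \leq Cd^2 \qquad\text{and}\qquad \E_v \sup |\partial_g P|^2 \leq Cd^4,
\]
with suprema over the slab. Inside the slab,~$A \sd B$ has $\nu$-measure at most~$C\sqrt{\psi_v}$ on the part~$t \leq 1$ of a meridian. The rest of~$A \sd B$, including~$F$, has measure~$O(\Psi)$. Now~\eqref{eq:components} follows from~\eqref{eq:pi} and the Cauchy--Schwarz inequality.

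\smallskip
\textit{Step 2: two explicit functions.} The measure~$T\bar w$ has a density~$\rho$ with respect to~$\omega$. As a function of~$s = g^2$ it is proportional to $(1 - s/(n-a^2))_+^{(n-4)/2}(1 - s/n)^{-(n-3)/2}$, so
\[
(\log\rho)'(s) = \frac{3 - s - (n-3)(a^2-1)}{2(n-s)(n-a^2-s)}.
\]
Hence~$\rho$ is nonincreasing for~$s \geq 3$, and $|\rho(s)/\rho(0) - 1| \leq C(\eps/n + n^{-2})(1 + s^2)$ for all~$s$. As~$\rho$ has mean~$1$, we get~$\rho = 1 + O(\eps/n + n^{-2})$ for bounded~$s$, and~$\rho \leq 1 + o(1/n)$ everywhere. Moreover,~$\rho - \rho(a^2)$ is~$o(|t|/n)$ for~$t \leq 1$ and at least~$-Ct/n$ for~$t > 1$. Since~$h_0 = 0$,
\begin{equation}\label{eq:term1}
\int Th\, d\bar w = \int (\rho - \rho(a^2)) h\, d\omega \geq -\frac Cn \int_F t\, d\omega - o(\Psi/n).
\end{equation}

Next, $T\chi_B = G_{n-1}\bigl(a\sqrt{(n-1)/(n-g^2)}\bigr)$. The computation of~$\rho$ with~$a = 1$ shows that $G_{n-1}'/G_n' = 1 + O(n^{-2})$ on bounded intervals. At~$t = 0$ the argument of~$G_{n-1}$ is at least~$a + c\eps/n$, so there~$T\chi_B \geq b_{n-1} + \eps + c\eps/n$. Taylor expansion in~$t/n$ and monotonicity give a number~$\kappa' \asymp 1$ such that
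\[
T\chi_B - b_{n-1} - \eps \geq \frac{c\eps}{n} + \begin{cases} \kappa' t/n - Ct^2/n^2 & \text{if~$t \leq 1$,}\\ ct/n & \text{if~$t > 1$.}\end{cases}
\]
Using~\eqref{eq:pi} and~$\omega(F) \leq \int_F t\, d\omega$, we obtain
\begin{equation}\label{eq:term2}
n \int (T\chi_B - b_{n-1} - \eps)\, dw \geq c\eps + c\,\E_v\psi_v + (c\Lambda - C)\int_F t\, d\omega - o(\Psi).
\end{equation}

\smallskip
\textit{Step 3: the excess.} We show that~$\int Th\, d\zeta = o(\Psi/n)$. By~\eqref{eq:eigen} and~\eqref{eq:components}, the degrees~$d \geq 4$ contribute~$O(\Psi/n^2)$, so we need~$\int h_2\, d\zeta = o(\Psi)$. The choice of~$B$ makes~$e$ an eigenvector of the form~$h_2$. Thus
\[
h_2 = \alpha(g^2 - 1) + (1 - g^2/n) H(v)
\]
for a form~$H$ on~$e^\perp$, with~$|\alpha| + \|H\|_4 = O(\sqrt\Psi)$. By~\eqref{eq:moments}, the first term contributes~$O(\Psi^{3/2})$. For the second, the set~$F$ and the meridians with~$\pi_v = 0$ contribute~$O(\Psi^{3/4}\|H\|_4) = O(\Psi^{5/4})$. The other meridians contribute $-n^{-1}\int tH\, dw^1 = O(\Psi/n)$.

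Since~$\eps_x = T\chi_B(x) + Th(x) - b_{n-1}$, adding~\eqref{eq:term1} and~\eqref{eq:term2} and taking~$\Lambda$ large gives the first inequality in~\eqref{eq:goal}.

\smallskip
\textit{Step 4: the deviation.} If~$x \in A$ and~$g(x)^2 > n/2$, then~$T\chi_B(x) > 0.8$, while $T\chi_A(x) \leq \beta_{n-1} < 0.7$. These points therefore have measure at most $C\|Th\|^2 = O(\Psi/n^2)$. As~$\Psi_x \leq 1$, we can ignore them.

For the other~$x$ we compare~$A \cap x^\perp$ with the band~$B \cap x^\perp$. With~$\xi = |th|$ this gives
\[
\Psi_x \leq \frac{n-1}{n - g(x)^2}\, T\xi(x) \leq (1 + o(1/n))\,(1 + 2|t(x)|/n)\, T\xi(x).
\]
The measure~$\tilde\zeta = (1 + 2|t|/n) w - \bar w$ satisfies the same bound~\eqref{eq:components} as~$\zeta$, by the same proof, and its total mass is~$M - 1 + o(1/n)$. We have~$\xi_0 = \Psi$ and~$\|\xi\|^2 \leq n\Psi$. Since~$\|\xi\|_4 \leq C$, we also get~$\|\xi_2\| \leq C\Psi^{2/3}$ from~\eqref{eq:hyper} and Hölder's inequality. Therefore
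\[
\int T\xi\, d\tilde\zeta = (M - 1)\Psi + o(\Psi/n) + O(\Psi^{7/6}/n) + O(\Psi/n^{3/2}).
\]
Finally, $\int T\xi\, d\bar w = \langle \rho, \xi\rangle \leq \Psi + o(\Psi/n)$. This gives the second inequality in~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix~$m$ so large that Theorem~\ref{thm:fixed} holds for~$m$ and Lemma~\ref{lem:step} holds in all higher dimensions. Choose~$n_0$ with~$c_* \sum_{k=m+1}^{n_0} 1/k > L_m$. Suppose that~$n \geq n_0$ and that~$A \subseteq S^{n-1}$ is frame-free with~$\eps(A) \geq 0$ and~$\Psi(A) > 0$. Apply Lemma~\ref{lem:step} with~$L = 0$. The slice it gives is frame-free and has positive excess, hence positive deviation, so we can apply the lemma again. In dimension~$m$ we arrive at a frame-free set with~$\eps > L_m\Psi$, a contradiction. Thus~$\eps(A) \geq 0$ forces~$\Psi(A) = 0$, and then~$A$ is a critical band up to a null set.
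\end{proof}

\section{Weak limits in a fixed dimension}\label{sec:fixed}

To prove Theorem~\ref{thm:fixed} we magnify a thin layer around the boundary of a band and pass to a weak* limit. In this section constants may depend on the dimension, unless they are called absolute.

\subsection{Thin layers}

In~$\R^k$, consider forms~$Q$ in a small neighborhood of the form~$g^2 - 1$. Near the latitude~$g = 1$ the pair~$(v, Q)$ is a smooth system of coordinates. Let~$H^r$ denote the Sobolev spaces on the sphere. The trace theorem, applied to the level sets of~$Q$, gives for small~$s > 0$
\begin{equation}\label{eq:trace}
\int_{|Q| < s} f^2\, d\omega \leq Cs\|f\|_{H^{2/3}}^2 \qquad\text{and}\qquad \|u\|_{H^{-2/3}} \leq C\sqrt s\, \|u\|,
\end{equation}
where the second inequality is dual to the first and holds for~$u$ supported in~$\{|Q| < s\}$. For~$k \geq 5$ the decay of~$\lambda_d$ shows that~$T$ maps~$H^{-3/4}$ boundedly to~$H^{3/4}$.

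\begin{lemma}\label{lem:layer}
For~$k \geq 4$ there is~$c_k > 0$ such that, if the form~$Q$ is within distance~$c_k$ of~$g^2 - 1$ and~$0 < s \leq c_k$, then every frame-free~$A \subseteq S^{k-1}$ satisfies $\omega(\{|Q| < s\} \setminus A) \geq c_k s$.
\end{lemma}

\begin{proof}
Map an orthonormal basis to the zero-sum vector~$(Q(x_1), \ldots, Q(x_k))$. For~$Q = g^2 - 1$ this map is a submersion along its nonempty zero set. Indeed,~$(g(x_i))_i$ ranges submersively over the sphere of radius~$\sqrt k$, and on the zero set all its coordinates are~$\pm1$. By compactness the same holds, uniformly, for nearby~$Q$. So a random basis lies in~$\{|Q| < s\}$ with probability~$\asymp s^{k-1}$. The same argument in~$x_i^\perp$ shows that, given~$x_i$, this probability is at most~$Cs^{k-2}$. Every such basis has a vector outside~$A$, so $cs^{k-1} \leq kCs^{k-2}\,\omega(\{|Q| < s\} \setminus A)$.
\end{proof}

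Take forms~$Q_j \to g^2 - 1$, positive numbers~$\eta_j \to 0$, and frame-free sets~$A_j \subseteq S^{k-1}$. Read~$\chi_{A_j}$ in the coordinates~$v$ and~$t = Q_j/\eta_j$. On bounded ranges of~$t$ we have $d\omega = (\kappa_k + o(1))\,\eta_j\, dv\, dt$ for a constant~$\kappa_k > 0$, where~$dv$ is the uniform probability measure. A weak* limit $\phi\colon S^{k-2} \times \R \to [0,1]$ of such a sequence is a \defi{tangent function} in dimension~$k$.

The next lemma is the counterpart of the limit argument in~\cite[\S5.2]{BKOV}.

\begin{lemma}\label{lem:slice}
Let~$\phi$ be a tangent function in dimension~$k \geq 5$. For almost every~$(v, t)$ with~$\phi(v, t) > 0$, the function $(v', t') \mapsto \phi(v', t' - t/(k-1))$, where~$v'$ ranges over the sphere $\{v' : v \cdot v' = -1/(k-1)\}$, is a tangent function in dimension~$k - 1$.
\end{lemma}

\begin{proof}
Let~$x_j$ be the point with coordinates~$(v, t)$ at stage~$j$. On the unit sphere of~$x_j^\perp$, the function~$Q_j + \eta_j t/(k-1)$ is a form. After rotations that identify the spaces~$x_j^\perp$ with their limit, it converges to the form~$g^2 - 1$ of that space, whose latitude~$g = 1$ corresponds to the sphere in the statement.

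For~$\theta \in L^2(S^{k-2} \times \R)$ supported in a fixed range of~$t$, let~$T_j\theta$ be~$\eta_j^{-1}T\theta$, where both~$\theta$ and~$T\theta$ are read in the coordinates of stage~$j$. By~\eqref{eq:trace}, the~$T_j$ are uniformly bounded from~$L^2$ to~$L^2_{\rm loc}$. For continuous~$\theta$, and so by density for all~$\theta$,
\[
T_j\theta(v, t) \to \kappa_{k-1} \iint_{v \cdot v' = -1/(k-1)} \theta(v', t')\, dv'\, dt' \quad\text{in~$L^2_{\rm loc}$.}
\]
If~$\theta_j \to 0$ weakly, then the functions~$\theta_j/\eta_j$ on the sphere are bounded in~$H^{-2/3}$ and tend to~$0$ as distributions. They thus tend to~$0$ in~$H^{-3/4}$, whence~$T_j\theta_j \to 0$ in~$L^2_{\rm loc}$.

Apply this to~$\theta_j = (\chi_{A_j} - \phi)\theta$ for a countable dense family of continuous compactly supported~$\theta$, and pass to a subsequence along which all these limits hold almost everywhere. For almost every~$(v, t)$, the slices~$A_j \cap x_j^\perp$ then converge weak* to the function in the statement. The set of~$(v, t)$ for which~$x_j \in A_j$ only finitely often is, up to a null set, contained in~$\{\phi = 0\}$. For the other~$(v, t)$, infinitely many of the slices are frame-free.
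\end{proof}

\subsection{Functions on regular simplices}

Let~$v_1$, \dots,~$v_m$ be the vertices of a random regular simplex inscribed in~$S^{m-2}$. Reflect~$v_1$, $v_2$,~$v_3$ in their centroid to get~$v_1'$, $v_2'$,~$v_3'$. Together with~$v_4$, \dots,~$v_m$, these again form a uniformly distributed regular simplex. For a function~$q$ on~$S^{m-2}$, put
\[
\partial q = \sum_{i=1}^3 (q(v_i) - q(v_i')).
\]

\begin{lemma}\label{lem:rigid}
Let~$m \to \infty$ and let~$q$ be functions on~$S^{m-2}$ with~$\|q\|_1 \leq 2$, $q_0 \to 0$, and~$\E|\partial q| \to 0$. Then there are sums~$p$ of harmonics of degrees~$1$ and~$2$ with~$\|q - p\|_1 \to 0$.
\end{lemma}

\begin{proof}
For~$i \neq j$, the inner products~$v_i \cdot v_j$, $v_i \cdot v_i'$, and~$v_i \cdot v_j'$ are constants that tend to~$0$, $-1/3$, and~$2/3$. By~\eqref{eq:limit} and~\eqref{eq:hyper}, two of the six points both lie in a set~$S$ with probability at most
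\[
C_D\, \omega(S)^{3/2} + ((3/4)^D + o(1))\, \omega(S)
\]
for every fixed~$D$, with~$C_D$ independent of~$m$. This is at most~$10^{-4}\omega(S)$ when~$m$ is large and~$\omega(S)$ is below an absolute constant.

Let~$N(s) = \omega(|q| > s) \leq 2/s$. If~$|q(v_1)| > 6s$, then~$|\partial q| > s$ or~$|q| > s$ at one of the other five points. So for~$s$ above an absolute constant,
\[
N(6s) \leq 6^{-3} N(s) + \Prob(|\partial q| > s).
\]
Iterate this inequality, and also its integral over~$[s, \infty)$. For fixed large~$s$ we get $N(s) \leq Cs^{-3} + o(1)$ and $\int_s^\infty N \leq Cs^{-2} + o(1)$, with~$C$ absolute. The truncation~$\bar q$ of~$q$ to~$[-s, s]$ therefore satisfies
\[
\|q - \bar q\|_1 \leq Cs^{-2} + o(1) \qquad\text{and}\qquad \E(\partial\bar q)^2 \leq C/s + o(1).
\]
By~\eqref{eq:limit}, for~$d \geq 1$ the coefficient of~$\|\bar q_d\|^2$ in~$\E(\partial\bar q)^2$ is $6(1 - (-1/3)^d - 2(2/3)^d) + o(1)$, uniformly in~$d$. All coefficients are nonnegative, and for~$d \geq 3$ they exceed~$2$. Hence $\|q - \bar q_1 - \bar q_2\|_1 \leq Cs^{-1/2} + o(1)$, and~$s$ is arbitrary.
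\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Fix a large~$m$ and suppose that there are frame-free sets~$A_j \subseteq S^{m-1}$ whose excesses and deviations satisfy~$\eps_j/\Psi_j \to \infty$. Then~$\Psi_j \to 0$. Rotate so that the minimizing bands have a common axis. Along a subsequence, the~$A_j$ converge in measure to a band~$B$ of measure at least~$b_m$. Almost no basis lies in~$B$, so~$B$ is critical. Hence~$\eps_j \to 0$ and~$\omega(A_j \sd B) \leq C(\eps_j + \sqrt{\Psi_j})$.

\smallskip
\textit{Step 1: the nearest quadric.} Let~$p$ be a sum of harmonics of degrees~$1$ and~$2$ on~$S^{m-2}$. There is a unique form~$\hat p$ on~$\R^m$ that vanishes at~$e$ and equals~$p(v)$ on the latitude~$g = 1$. Put~$R_p = \{g^2 - 1 - \hat p < 0\}$. For small~$p$ we have~$\omega(R_p \sd B) \asymp \|p\|$. Moreover,~$\omega(R_p)$ is smooth in~$p$, and its gradient at~$0$ vanishes because~$p$ has mean zero.

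Let~$p_j$ minimize~$\omega(A_j \sd R_p)$ over a small closed ball around~$0$, and write the minimum as~$\kappa_m\eta_j$. Then~$\|p_j\| \leq C(\eps_j + \sqrt{\Psi_j})$, so for large~$j$
\begin{equation}\label{eq:bigger}
\omega(R_{p_j}) \leq b_m + C(\eps_j^2 + \Psi_j) < \omega(A_j).
\end{equation}
In particular~$\eta_j > 0$. Put~$Q_j = g^2 - 1 - \hat p_j$ and~$D_j = R_{p_j} \setminus A_j$. By~\eqref{eq:bigger}, we have $\omega(D_j) \leq \kappa_m\eta_j/2 \leq \omega(A_j \setminus R_{p_j})$.

\smallskip
\textit{Step 2: no mass escapes upward.} We claim that for some~$\gamma > 0$ and all~$\Lambda \geq 1$,
\begin{equation}\label{eq:tight}
\limsup_{j \to \infty} \eta_j^{-1}\, \omega(A_j \cap \{Q_j > \Lambda\eta_j\}) \leq C\Lambda^{-\gamma}.
\end{equation}
Let~$s_0$ be a small constant and let~$\eta_j \leq s \leq s_0$. Put $u = s^{-1}\chi_{D_j \cap \{Q_j > -s\}}$. For~$x \in A_j$ with~$s < Q_j(x) \leq 2s$, apply Lemma~\ref{lem:layer} in~$x^\perp$ to the form~$Q_j + Q_j(x)/(m-1)$ and the width~$s/m$. This layer lies in~$\{-s < Q_j < 0\}$, so~$Tu(x) \geq c$.

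By~\eqref{eq:trace} we have $\|u\|_{H^{-2/3}}^2 \leq C\eta_j/s$, and also $\|u\|_{H^{-m}} \leq C\|u\|_1 \leq C\eta_j/s$. Interpolation gives $\|u\|_{H^{-3/4}}^2 \leq C(\eta_j/s)^{1+\gamma}$ for some~$\gamma > 0$. Using~\eqref{eq:trace} for~$Tu$, we get
\[
\omega(A_j \cap \{s < Q_j \leq 2s\}) \leq C\eta_j (\eta_j/s)^\gamma.
\]
If~$x \in A_j$ and~$Q_j(x) > s_0$, then for large~$j$ the set~$R_{p_j} \cap x^\perp$ contains a band wider than the critical one by a fixed amount. So~$T\chi_{D_j}(x) \geq c$, again by Lemma~\ref{lem:layer}. By the same interpolation, these~$x$ have measure at most~$C\eta_j^{1+\gamma}$. Summing over dyadic~$s$ gives~\eqref{eq:tight}.

\smallskip
\textit{Step 3: the limit.} Pass to a subsequence that defines a tangent function~$\phi$. Let
\[
q(v) = \operatorname{ess\,sup}\{\, t : \phi(v, t) > 0\,\} \qquad\text{and}\qquad z(v) = \int_{-\infty}^0 (1 - \phi(v, t))\, dt.
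\]
From Step~1 and~\eqref{eq:tight} we get
\begin{equation}\label{eq:balance}
\int q_-\, dv \leq \int z\, dv \leq \tfrac12 \leq \iint_{t > 0} \phi\, dv\, dt \leq \int q_+\, dv.
\end{equation}

Fix~$p$ and let~$R_j' = R_{p_j + \eta_j p}$. Since the gradient of~$\omega(R_p)$ at~$p_j$ tends to~$0$,~\eqref{eq:bigger} gives~$\omega(R_j') \leq \omega(A_j) + o(\eta_j)$. By the minimality of~$p_j$,
\[
\kappa_m\eta_j \leq \omega(A_j \sd R_j') \leq 2\omega(A_j \setminus R_j') + o(\eta_j).
\]
In the limit~$R_j'$ becomes~$\{t < p(v)\}$, so~\eqref{eq:tight} yields
\begin{equation}\label{eq:far}
\|q - p\|_1 \geq \iint_{t > p(v)} \phi\, dv\, dt \geq \tfrac12 \qquad\text{for every~$p$.}
\end{equation}

\smallskip
\textit{Step 4: slicing down to dimension~$4$.} Apply Lemma~\ref{lem:slice}~$m - 4$ times. Consider a regular simplex~$(v_1, \ldots, v_m)$ and numbers~$t_1$, \dots,~$t_{m-4}$ with~$\phi(v_i, t_i) > 0$, and let~$S = \sum_i t_i$. For almost all such choices,~$\phi(v, t - S/4)$ is a tangent function in dimension~$4$, where~$v$ ranges over the $2$-sphere through the last four vertices. Let~$Z$ be the mean of~$z$ on that sphere, so~$\E Z \leq 1/2$. If~$S > 0$, then Lemma~\ref{lem:layer} with~$k = 4$ and width~$\eta_j S/4$ gives in the limit~$\kappa_4 Z \geq c_4 S/4$. Letting~$t_i$ approach~$q(v_i)$, we find that
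\begin{equation}\label{eq:simplex}
q(v_1) + \cdots + q(v_{m-4}) \leq C_0 Z
\end{equation}
almost surely, where~$C_0$ is absolute.

Taking expectations and using~\eqref{eq:balance}, we see that~$q$ is integrable with $0 \leq q_0 \leq C_0/(m-4)$. So~$\|q\|_1 \leq 2$ for large~$m$. Now form~$l = \lfloor (m-4)/3 \rfloor$ disjoint triples among the first~$m - 4$ vertices. Reflecting any of these triples in their centroids preserves both the law of the simplex and~$Z$. So almost surely~\eqref{eq:simplex} holds for all~$2^l$ choices. Take for each triple the position with the larger sum of~$q$. The expectation of the resulting inequality gives
\[
(m-4)\, q_0 + (l/2)\, \E|\partial q| \leq C_0/2.
\]
Thus~$\E|\partial q| \leq C_0/l$. If the theorem failed for arbitrarily large~$m$, Lemma~\ref{lem:rigid} would contradict~\eqref{eq:far}.
\end{proof}

\section{Dimension three}

On~$S^2$, the bases with all three vectors on the upper boundary of the critical band form a circle, up to order. This circle can be deformed freely, and some deformations gain area.

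\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let~$z_0 = 1/\sqrt3$, $r = \sqrt{2/3}$, and~$f(s) = (r\cos s, r\sin s, z_0)$. For small~$\delta > 0$, let~$\Gamma(s)$ be obtained by rotating~$f(s)$ through the angle~$\delta$ about the axis~$(\cos 3s, -\sin 3s, 0)$. The axis has period~$2\pi/3$. So with~$s_i = s + 2\pi i/3$, the three vectors~$\Gamma(s_i)$ are orthonormal for every~$s$.

The height and longitude of~$\Gamma(s)$ are
\[
z = z_0 + \delta r\sin 4s - \delta^2 z_0/2 + O(\delta^3), \qquad \varphi = s - \delta (z_0/r)\cos 4s + O(\delta^2),
\]
with smooth periodic remainders. Thus~$\Gamma$ is a graph~$z = h(\varphi)$. Let~$A$ be the open region between~$\Gamma$ and~$-\Gamma$. Then
\[
\omega(A) = \frac1{2\pi}\int_0^{2\pi} z\varphi'\, ds = z_0\bigl(1 + \tfrac32\delta^2 + O(\delta^3)\bigr) > b_3.
\]

Suppose that~$A$ contains an orthonormal basis for arbitrarily small~$\delta$. The squared heights of its vectors add up to~$1$, so after changes of sign they all have height~$z_0 + o(1)$. Suitably ordered, the basis is then obtained from some~$(\Gamma(s_i))_i$ by a rotation with a horizontal rotation vector~$u = o(1)$. At its $i$th vector,~$z - h(\varphi)$ equals the vertical component of~$u \times f(s_i)$ up to an error~$o(|u|)$. The largest of these three components is at least~$r|u|/2$. So one of the vectors has~$z \geq h(\varphi)$ and is not in~$A$, a contradiction.
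\end{proof}

\appendix

\section{Steepest descent and a proof of Theorem~\ref{thm:quadrics}}\label{apx:quadrics}

Let~$a_1 \geq \cdots \geq a_n$ be the eigenvalues of~$Q$. With~$N_i$ independent standard Gaussians and~$X = \sum_i a_i(N_i^2 - 1)$, we have~$\omega(Q < 0) = 1 - \Prob(X > 0)$. For imaginary~$s$ we have~$\E e^{sX/2} = e^{K(s)}$, where
\[
K(s) = \tfrac12\sum_i \ell(a_i s) \qquad\text{and}\qquad \ell(z) = -z - \log(1 - z).
\]

The derivative $K'(s) = \frac12\sum_i a_i^2/(s^{-1} - a_i)$ has no zero in the upper half-plane. A curve~$s(u)$ with~$K(s(u)) = -u$ leaves the origin in the direction of the positive imaginary axis. It cannot return to the real axis:~$K \geq 0$ on~$(1/a_n, 1/a_1)$, the real part of~$K$ tends to~$+\infty$ at the points~$1/a_i$, and the imaginary part has a nonzero limit at all other real points. Since~$\sum_i a_i = 0$, the real part of~$K$ tends to~$-\infty$ as~$|s| \to \infty$. So the curve is defined for all~$u > 0$ and tends to infinity. Let~$\theta(u) = \arg s(u)$. Moving the contour in the Fourier inversion formula to this curve and integrating by parts gives
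\begin{equation}\label{eq:angle}
\Prob(X > 0) = \frac12 + \frac1\pi \operatorname{Im}\int_0^{i\infty} e^{K(s)}\, \frac{ds}{s} = \frac1\pi\int_0^\infty e^{-u}\theta(u)\, du,
\end{equation}
where the imaginary part is taken under the integral sign.

For~$X = N_1^2 - 1$ the corresponding curve is $s = 1 - \varphi\cot\varphi + i\varphi$ with~$0 < \varphi < \pi$. It lies in the first quadrant, where~$e^K$ vanishes at infinity, so~\eqref{eq:angle} holds here too. Along it,
\[
\cot\theta = 1/\varphi - \cot\varphi \qquad\text{and}\qquad 2u = 1 - \varphi\cot\varphi + \log(\varphi/\sin\varphi)
\]
both increase from~$0$ to~$\infty$. Write~$2u = U(\theta)$ and~$|s| = \rho_*(\theta)$ on this curve. Then~$U$ is decreasing, and with~$\theta_*(u) = U^{-1}(2u)$ we have $1 - b = \pi^{-1}\int_0^\infty e^{-u}\theta_*(u)\, du$.

We show that~$\theta(u) \geq \theta_*(u)$ for our original~$X$. We may assume~$\theta = \theta(u) < \pi/2$. Differentiation with respect to the real variable~$\rho$ gives
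\[
\frac{d}{d\rho}\operatorname{Im}\ell(\rho e^{i\theta}) = \frac{\rho\sin\theta\,(2\cos\theta - \rho)}{|1 - \rho e^{i\theta}|^2}
\]
and
\[
J_\theta(\rho) := \cot\theta\,\operatorname{Im}\ell(\rho e^{i\theta}) - \operatorname{Re}\ell(\rho e^{i\theta}) = \int_0^\rho \frac{r\, dr}{|1 - re^{i\theta}|^2} \geq 0.
\]
By the first formula,~$\operatorname{Im}\ell(\rho e^{i\theta}) > 0$ for all nonzero~$\rho < \rho_*(\theta)$. Put~$\rho_i = a_i|s(u)|$. Since~$K(s(u))$ is real, we must have~$\rho_1 \geq \rho_*(\theta)$. By the second formula,
\begin{equation}\label{eq:J}
2u = \sum_i J_\theta(\rho_i) \geq U(\theta) + \sum_{i \geq 2} J_\theta(\rho_i).
\end{equation}
So~$\theta(u) \geq \theta_*(u)$, and~\eqref{eq:angle} gives~$\omega(Q < 0) \leq b$.

Suppose now that~$\omega(Q < 0) \to b$. By~\eqref{eq:angle}, every subsequence has a further subsequence along which~$\theta(u) \to \theta_*(u)$ for some fixed~$u > 0$. Since~$J_\theta(\rho) \geq c\min\{\rho^2, 1\}$, we get from~\eqref{eq:J} that~$\sum_{i \geq 2}\rho_i^2 \to 0$, while~$\rho_1$ stays bounded away from~$0$. Hence~$\sum_{i \geq 2} a_i^2 = o(a_1^2)$. With~$e$ an eigenvector for~$a_1$, this gives $\|nQ/a_1 - (g^2 - 1)\| \to 0$. By~\eqref{eq:anti}, the sets~$\{Q < 0\}$ and~$\{|g| < 1\}$ then differ by a set of measure~$o(1)$. \qed

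\end{document}
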